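\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Growth types of $\ZZ^d$ subshifts of finite type and Shearer's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_n(X)$ count the patterns of side $n$ in a $\ZZ^d$ shift of finite type, $d\ge2$. For superpolynomial growth we classify the sequences $\log N_n(X)$, up to arbitrarily small relative errors and bounded shifts of $n$. There are only two restrictions: upper semicomputability, and Shearer's inequality for cubes. With no growth hypothesis, we classify $N_n(X)$ up to dilation and polynomial factors. This refines Meyerovitch's theorem on entropy dimensions, and corrects one of its three parts.
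\end{abstract}

\maketitle

\section{Introduction}

Fix a finite alphabet $\Sigma$. A \emph{$\ZZ^d$-subshift} is a nonempty set $X\subset\Sigma^{\ZZ^d}$ consisting of the configurations that avoid some list of finite patterns. It is a \emph{shift of finite type} (SFT) if the list can be taken finite, and \emph{effectively closed} if it can be taken recursively enumerable. Write $N_n(X)$ for the number of patterns of side $n$ that occur in $X$.

For a one-dimensional SFT, the sequence $N_n$ is governed by a matrix. For $d\ge2$ it is governed by computability. Hochman and Meyerovitch \cite{HM} proved that the entropies $\lim n^{-d}\log N_n$ of $\ZZ^d$ SFTs are exactly the non-negative upper semicomputable reals. Meyerovitch \cite{Me}, building on an example of Tsirelson, classified the entropy dimensions, which are the upper and lower limits of $\log\log N_n/\log n$. Later work treats entropy dimensions of minimal SFTs \cite{GS} and of sofic shifts \cite{CGPV}, as well as surface entropies \cite{CV}. These results classify numbers extracted from the sequence, and an entropy dimension locates $\log N_n$ at best within a factor $n^{o(1)}$. For arbitrary one-dimensional subshifts, the whole sequence has been classified up to dilation of $n$ \cite{GMZ}.

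In this paper we classify the sequence $\log N_n$ of a multidimensional SFT to first order. When the growth is superpolynomial, it is subject only to upper semicomputability and to Shearer's entropy inequality. In particular, every effectively closed subshift of superpolynomial growth grows like an SFT of the same dimension. For example, there are SFTs with $\log N_n$ asymptotic to $\pi\sqrt n$, to $n^d/\log\log n$, and to $\log n\log\log n$.

The main result is Theorem \ref{main}. In Section \ref{remarks} we deduce which pairs of lower and upper entropy dimensions occur together, and show that the growth hypothesis cannot be relaxed to a polynomial lower bound.

\section{Growth types of subshifts}

Unless stated otherwise, $d\ge2$. We put $\NN=\{1,2,\dots\}$ and $\log=\log_2$. A \emph{box} is a product of finite intervals of integers, called its \emph{sides}. An \emph{$n$-cube} is a box whose sides all have $n$ elements. As usual, $f\sim g$ means $f(n)/g(n)\to1$.

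For non-decreasing $f,g:\NN\to[0,\infty)$, write $f\approx g$ if for every $\eps>0$ there is $L$ such that, for all large $n$,
\[
f(n)\le(1+\eps)g(n+L)\qquad\text{and}\qquad g(n)\le(1+\eps)f(n+L).
\]
The \emph{growth type} of $X$ is the $\approx$-class of $\log N_n(X)$. It determines the entropy and both entropy dimensions.

\begin{lem}
The growth type is a conjugacy invariant. If $f(n+1)\sim f(n)$, then $g\approx f$ is equivalent to $g\sim f$.
\end{lem}

\begin{proof}
A conjugacy $X\to Y$ and its inverse are block maps, so $N_n(Y)\le N_{n+L}(X)$ and $N_n(X)\le N_{n+L}(Y)$ for some $L$. For the second claim, note that $f(n\pm L)\sim f(n)$ for each fixed $L$.
\end{proof}

Passing to a higher block presentation replaces $N_n$ by $N_{n+1}$. So a relation $\log N_n(X)\sim f(n)$ survives all conjugacies only if $f(n+1)\sim f(n)$, and in that case it is captured exactly by the growth type.

We also use a coarser relation: $N\asymp N'$ if there is $C\in\NN$ with $N(n)\le Cn^CN'(Cn)$ and $N'(n)\le Cn^CN(Cn)$ for all $n$.

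A function $f:\NN\to\mathbb R$ is \emph{upper semicomputable} if the set of $(n,q)\in\NN\times\mathbb Q$ with $f(n)<q$ is recursively enumerable.

\section{A Robinson-type SFT with two bases}

We need a variant of Robinson's tiling \cite{Ro}, and of the $p$-adic SFTs of \cite{Me}, in which the two axes use different bases.

Let $p\ge3$ and $\xi\in\varprojlim\ZZ/p^k\ZZ$. The \emph{level} of $s\in\ZZ$ is the least $k\ge1$ with $s\not\equiv\xi\pmod{p^k}$. Its \emph{digit} is $(s-\xi)/p^{k-1}\bmod p$, an element of $\{1,\dots,p-1\}$. If $s=\xi$, the level is infinite and the digit is chosen freely in this set. The sequence of digits is a \emph{$p$-ruler}.

Among any $p^2$ consecutive terms, the class of $\xi$ is the only class modulo $p$ on which the ruler is not constant. Along that class we see a ruler again. Hence each finite level can be read off from a finite part of the ruler. An interval of length at most $p^k$ contains at most one integer of level greater than $k$, so the word it carries is given by $\xi\bmod p^k$ and at most one free digit. In particular, the $p$-rulers form an effectively closed subshift.

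\begin{prop}\label{skeleton}
For $p,q\ge3$ there is a $\ZZ^2$ SFT $X_{p,q}$, some of whose symbols are called nodes, with the following properties.
\begin{enumerate}
\item In every point the columns display a $p$-ruler and the rows a $q$-ruler. Every pair of rulers occurs.
\item A site whose row or column has finite level is a node if and only if the two levels are equal.
\item $N_n(X_{p,q})$ is bounded by a polynomial in $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Everything below is accompanied by its mirror image, in which rows and columns, and $p$ and $q$, are exchanged. Rows are read rightwards and columns upwards.

Each column has a constant \emph{label} in $\ZZ/p^2\ZZ$, not divisible by $p$. The label modulo $p$ is the digit it displays. Each row carries a \emph{flag}, which is up or down, and a \emph{counter} in $\ZZ/p^2\ZZ$. At each site the counter either stays or increases by one. In the second case we say that the row \emph{ticks}, and the counter at that site means the new value. The rules are:
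\begin{itemize}
\item[(R1)] The columns are numbered consecutively modulo $p$. A column with a nonzero number has that number as its digit, and ticks everywhere.
\item[(R2)] A node is a site where both lines tick. At a node, the counter of the row equals the label of the column.
\item[(R3)] If a row ticks with counter $pc$, where $c\not\equiv0\pmod p$, we say that it \emph{calls} the column. The column must then have digit $c$ and arrive with its flag down.
\item[(R4)] The flag of a column goes up when a row of digit $q-1$ calls it, goes down when the column ticks, and is otherwise unchanged.
\end{itemize}
By (R2), a column does not tick where it is called.

We show by induction on $k$ that there are $\xi\bmod p^k$ for the columns and $\zeta\bmod q^k$ for the rows such that every line of level $j\le k$ has the correct digit and ticks exactly at the perpendicular lines of level at least $j$. For $k=1$ this is (R1).

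Assume it for $k$. By (R2), when a row of level $j\le k$ ticks at column $s$, its counter is $(s-\xi)/p^{j-1}$ modulo $p$. This vanishes at columns of level greater than $j$, so by (R2) those columns do not tick there. Also by (R2), all rows of level $k$ have the same counters. We can therefore lift $\xi$ modulo $p^{k+1}$ so that these counters are $(s-\xi)/p^{k-1}$ modulo $p^2$.

A column of level $k+1$ is now called by every row of level $k$, so it has the correct digit. Let $t$ be a row of level greater than $k$. The row $t-q^{k-1}$ raises the flag of our column, and the row $t+q^{k-1}$ finds it down. So the column ticks in between. It does so at $t$, because the other rows in between have level less than $k$. This completes the induction, and proves (2) and the first half of (1).

Conversely, given two rulers, use the ticks and counters just described, with the labels and flags they dictate. Let lines of infinite level never tick and keep their flags down. All rules then hold.

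For (3), let $k\ge1$ be least with $3^k\ge n$. The data on lines of level at most $k$ are determined by $\xi\bmod p^{k+1}$ and $\zeta\bmod q^{k+1}$, which leaves polynomially many choices. At most one other row and one other column meet a given $n$-square. They are determined there by their labels, their states on entry and the symbol at their crossing.
\end{proof}

\section{Shearer functions}

We call $f:\NN\to[0,\infty)$ a \emph{Shearer function} if
\begin{equation}\label{shearer}
f(n)\le\sum_j w_jf(n_j)\qquad\text{whenever}\qquad 1_Q\le\sum_jw_j1_{Q_j},
\end{equation}
where $Q$ is an $n$-cube, $Q_j$ is an $n_j$-cube, $w_j\ge0$, and the sum is finite. Such a function is non-decreasing and satisfies
\begin{equation}\label{subadd}
f(n)\le\lceil n/m\rceil^df(m).
\end{equation}
Hence $f(n)/n^d$ converges to its infimum. A finite-valued supremum of Shearer functions is a Shearer function.

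All measures below are non-negative and finitely supported, and $|\mu|$ is the total mass. The \emph{concentration function} $F_\mu(m)$ is the largest mass of an $m$-cube. Integrating the inequality between indicators in \eqref{shearer} shows that $F_\mu$ is a Shearer function. For a finite set $S$, we write $F_S$ for the concentration function of its counting measure.

\begin{lem}\label{dual}
A function $f$ is a Shearer function if and only if for every $n$ there is a measure $\mu$ on an $n$-cube with $|\mu|=f(n)$ and $F_\mu\le f$.
\end{lem}

\begin{proof}
Integrating against such a $\mu$ gives \eqref{shearer}. Conversely, maximize $|\mu|$ over measures on an $n$-cube $Q$, subject to $\mu(Q')\le f(m)$ for all $m\le n$ and all $m$-cubes $Q'\subset Q$. The dual linear program minimizes $\sum w_jf(n_j)$ over the fractional covers of $Q$ by subcubes, so both programs have value $f(n)$. Any $m$-cube meets $Q$ within a subcube of side $\min(m,n)$, so $F_\mu\le f$.
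\end{proof}

Call $f:\NN\to[0,\infty)$ \emph{regular} if $f(n)$ is non-decreasing and $f(n)/n^d$ is non-increasing. Uniform measures show that regular functions are Shearer functions. Positive regular functions satisfy $f(n+1)\sim f(n)$. General Shearer functions can jump: consider $F_S$, where $S$ is the set of corners of a cube.

\subsection{Approximation by boundedly many boxes}
The measures in Lemma \ref{dual} may be too complicated for an SFT to draw, so we simplify them. Because $f$ can jump, we cannot afford to distort distances by even a small proportion. A \emph{box measure} is a measure $\rho1_B$ with $B$ a box and $\rho\ge0$. Put $\|\mu-\nu\|=\sup_B|\mu(B)-\nu(B)|$, the supremum being over boxes.

\begin{lem}\label{boxes}
For every $d\ge0$ and $\eps>0$ there is $K$ such that for each measure $\mu$ on $\ZZ^d$ there is a sum $\nu$ of at most $K$ box measures with
\[
\|\nu-\mu\|\le\eps|\mu|\qquad\text{and}\qquad F_\nu\le F_\mu .
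\]
\end{lem}

\begin{proof}
We use induction on $d$. For $d=0$ the space is a point, and we take $\nu=\mu$. Let $d\ge1$, $|\mu|=1$, $\eps\le1/4$ and $F=F_\mu$. Implied constants depend only on $d$.

\smallskip\noindent\emph{Claim.} For $0<\delta\le\eps$ there are $K'$ and $\delta'\in(0,\delta)$, depending only on $d,\eps,\delta$, and a sum $\nu$ of at most $K'$ box measures such that:
\begin{itemize}
\item[(a)] $\|\nu-\mu\|=O(\delta)$;
\item[(b)] $F_\nu(m)\le(1+O(\eps))F(m)$ whenever $F(m)<\delta'$;
\item[(c)] $F_\nu(m)=O(F(m))$ for all $m$.
\end{itemize}

\smallskip
Granting this, apply it with $\delta_1=\eps$ and $\delta_{j+1}=\eps\delta_j'$ to get $\nu_1,\dots,\nu_\ell$, where $\ell=\lceil1/\eps\rceil$. By (a) and (b), we have $F_{\nu_j}(m)\le(1+O(\eps))F(m)$ unless $F(m)\in[\delta_j',\delta_j/\eps)$. These intervals are disjoint, so for each $m$ at most one $j$ is exceptional, and (c) applies to it. The average $\bar\nu$ of the $\nu_j$ therefore satisfies $F_{\bar\nu}\le(1+O(\eps))F$ and $\|\bar\nu-\mu\|=O(\eps)$. Dividing $\bar\nu$ by $1+O(\eps)$ proves the lemma with $O(\eps)$ in place of $\eps$, which suffices.

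We now prove the claim. In each direction, take an interval containing the projection of the support of $\mu$. Isolate the points where the marginal distribution function first reaches $\delta,2\delta,\dots$. This cuts the interval into at most $t=\lfloor2/\delta\rfloor+1$ intervals, each of which is a single point or has marginal mass at most $\delta$. Call their products \emph{cells}. Discard the cells of mass less than $\gamma=\delta t^{-d}$; their total mass is at most $\delta$. Put $\delta'=\gamma(\eps/2)^d$.

Order the intervals of all $d$ directions together by length, breaking ties arbitrarily. For an interval $I$, let $U_I$ be the union of the remaining cells whose greatest side is $I$. Writing the direction of $I$ first, $U_I=I\times V_I$, where $V_I\subset\ZZ^{d-1}$ is a disjoint union of at most $t^{d-1}$ boxes. Let $\mu_I$ be the projection of $\mu|_{U_I}$ to $\ZZ^{d-1}$. Then
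\begin{equation}\label{proj}
F_{\mu_I}(m)\le(|I|/m+1)F(m).
\end{equation}
Remove $\lfloor\eps|I|\rfloor$ points from each end of $I$, and let $u_I$ be the uniform probability on the remaining interval $I^\circ$. Put $\mu^*=\sum_Iu_I\otimes\mu_I$.

For a box $B$, we have $(u_I\otimes\mu_I)(B)=\mu(U_I\cap B)$ unless the corresponding side of $B$ meets $I$ without containing it. There are at most $2d$ such $I$, and none is a single point. Hence $\|\mu^*-\mu\|\le(2d+1)\delta$. If $B$ is an $m$-cube, then by \eqref{proj} each such $I$ contributes at most
\[
\min(1,2m/|I|)\,(|I|/m+1)F(m)\le3F(m).
\]
Hence $F_{\mu^*}\le(6d+1)F$.

Apply the lemma in dimension $d-1$ to $\mu_I$, with accuracy $\delta't^{-d}$, and restrict the result to $V_I$. This gives $\nu_I$ with $F_{\nu_I}\le F_{\mu_I}$ and $\|\nu_I-\mu_I\|\le\delta'|\mu_I|$. Then $\nu=\sum_Iu_I\otimes\nu_I$ is a sum of boundedly many box measures, and $\|\nu-\mu^*\|\le\delta'$. This proves (a), and also (c) when $F(m)\ge\delta'$. It remains to prove (b).

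Let $F(m)<\delta'$. A cell of $U_I$ has mass at least $\gamma$ and is covered by $\lceil|I|/m\rceil^d$ cubes of side $m$. So if $U_I\ne\emptyset$, then $\lceil|I|/m\rceil>2/\eps$, whence $m\le\lfloor\eps|I|\rfloor$. Consequently, if an $m$-cube $Q$ meets $I^\circ\times V_I$, then its corresponding side lies inside $I$, and every cell meeting $Q$ has $I$ as a side.

Suppose $Q$ also meets $J^\circ\times V_J$. Then $Q$ meets a cell with greatest side $I$ and a cell with greatest side $J$, and both cells have $I$ and $J$ among their sides. So $I=J$. Thus at most one term of $\nu$ gives mass to $Q$, and \eqref{proj} yields
\[
\nu(Q)\le\frac{m}{(1-2\eps)|I|}\Bigl(\frac{|I|}m+1\Bigr)F(m)\le\frac{1+\eps}{1-2\eps}F(m).\qedhere
\]
\end{proof}

\subsection{From boxes to grids}
For integers $r\ge0$ and $K\ge1$, an \emph{$(r,K)$-grid set} is a set
\[
S=\bigcup_{c=1}^K A_1^c\times\dots\times A_d^c,
\]
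where each $A_i^c$ is a finite, possibly empty, arithmetic progression contained in $3^{r+c-1}+3^{r+K}\ZZ$. The elements of $A_i^c$ have level $r+c$ in a $3$-ruler with $\xi=0$.

\begin{lem}\label{grids}
Let $f\ge1$ be an unbounded Shearer function with $f(n)=o(n^d)$, and let $\eps>0$. There is $K$ such that for every large $r$ there is $L$ with the following property. For each $n\ge3^r$, some $(n+L)$-cube contains an $(r,K)$-grid set $S$ with $F_S\le f$ and $|S|\ge(1-\eps)f(n)$.
\end{lem}

\begin{proof}
It suffices to get $|S|\ge(1-O(\eps))f(n)$ for $\eps\le1/4$, with a constant depending only on $d$. Take $K$ from Lemma \ref{boxes}. Choose $\eta\in(0,\eps)$ with $K((1+\eta)^d-1)\le\eps/2$, and put $E=K(1+1/\eta)^d$. Let $r$ be so large that $E\le\eps f(3^r)/2$, and put $P=3^{r+K}$. Choose an integer $H_0\ge P/\eta^2$ with $f(H_0)\le(\eta H_0/P)^d$. Put $T=\lceil1/\eps\rceil$ and $L=2H_0T^{2dK}$.

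Apply Lemma \ref{boxes} to the measure of Lemma \ref{dual}, restrict the result to the $n$-cube, and multiply by $1-\eps$. We get a sum of at most $K$ box measures, with mass at least $(1-2\eps)f(n)$ and concentration function at most $(1-\eps)f$.

We first thicken the boxes. Among the numbers $H=2H_0T^{2j}$, $0\le j\le dK$, there is one for which no side length lies in $(H/T,HT)$. Convolve with the uniform probability on an $H$-cube. This does not increase the concentration function. The convolution of the uniform probabilities on intervals of lengths $a\le b$ equals $1/b$ on an interval of length $b-a+1$, and here $b-a+1\ge(1-\eps)b$. Keeping only these plateaus, we get a measure $\nu=\sum_{c\le K}\rho_c1_{B_c}$ on an $(n+L)$-cube with
\[
F_\nu\le(1-\eps)f,\qquad|\nu|\ge(1-O(\eps))f(n),
\]
and with all sides of length at least $H_0$.

Fix $c$, and write $\rho=\rho_c$ and $B_c=\prod I_i$. If $\rho|B_c|<\eta^{-d}$, take the $c$-th grid empty. This loses total mass at most $E\le\eps f(n)$. Otherwise, by continuity there is $s>0$ such that the numbers $s_i=\min(s,\eta|I_i|)$ have product $1/\rho$. Since $\rho H_0^d\le f(H_0)$, we have $s\ge\rho^{-1/d}\ge P/\eta$. Hence $s_i\ge P/\eta$ for all $i$. Round $s_i$ up to a multiple $s_i'$ of $P$, so that $s_i'\le(1+\eta)s_i$, and put
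\[
A_i^c=I_i\cap(3^{r+c-1}+s_i'\ZZ),\qquad G_c=\prod_iA_i^c .
\]
Then $|A_i^c|\ge|I_i|/s_i'-1\ge(1-2\eta)|I_i|/s_i$, so $|G_c|\ge(1-2\eta)^d\rho|B_c|$. The grids are disjoint, so their union $S$ has the required size.

Let $Q=\prod J_i$ be an $m$-cube. If $m\le3^r$, then $|S\cap Q|\le1\le f(m)$, because $S\subset3^r\ZZ^d$. Let $m>3^r$. For a nonempty $G_c$, put $x_i=|I_i\cap J_i|/s_i$ and $y_i=\min(m,|I_i|)/s_i$. Then $x_i\le y_i$, and
\[
|G_c\cap Q|\le\prod(x_i+1),\qquad\prod x_i=\rho|B_c\cap Q|,\qquad\prod y_i\le f(m).
\]
If $m<s/\eta$, then all $y_i\le1/\eta$, and $|G_c\cap Q|\le E/K$. If $m\ge s/\eta$, then all $y_i\ge1/\eta$, and
\[
\prod(x_i+1)-\prod x_i\le\prod(y_i+1)-\prod y_i\le((1+\eta)^d-1)f(m).
\]
Summing over $c$ gives $|S\cap Q|\le\nu(Q)+\eps f(m)/2+E\le f(m)$.
\end{proof}

\section{A characterization of the growth types of SFTs}

\subsection{The main theorem}

\begin{thm}\label{main}
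Let $d\ge2$.
\begin{enumerate}
\item For a non-decreasing $g:\NN\to[0,\infty)$ with $g(n)/\log n\to\infty$, the following are equivalent:
\begin{enumerate}
\item $g\approx\log N_n(X)$ for some $\ZZ^d$ SFT $X$;
\item $g\approx\log N_n(X)$ for some effectively closed $\ZZ^d$-subshift $X$;
\item $g\approx f$ for some upper semicomputable Shearer function $f$.
\end{enumerate}
\item Up to $\asymp$, the sequences $N_n(X)$ of $\ZZ^d$ SFTs are exactly the sequences $2^{f(n)}$ with $f$ regular and upper semicomputable.
\end{enumerate}
\end{thm}

In particular, if $f$ is regular and upper semicomputable and $f(n)/\log n\to\infty$, then some $\ZZ^d$ SFT satisfies $\log N_n(X)\sim f(n)$.

\subsection{Necessity of the conditions}
Clearly (a) implies (b). Let $X$ be effectively closed, and put $\phi(n)=\log N_n(X)$. By compactness, the patterns absent from $X$ can be enumerated, so $\phi$ is upper semicomputable.

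Shearer's inequality \cite{CGFS} states that a random pattern $x$ on $Q$ has Shannon entropy $H(x)\le\sum w_jH(x|_{Q\cap Q_j})$ whenever $1_Q\le\sum w_j1_{Q_j}$. (The usual form has equal weights. Repeating sets gives rational weights, and approximation from above gives real ones.) Taking $x$ uniform among the patterns of $X$ on $Q$ shows that $\phi$ is a Shearer function. This application is standard; see \cite{DFR}. Thus (b) implies (c).

For (2), put $f(n)=\inf_m\phi(m)\max(1,n/m)^d$. This function is regular and upper semicomputable. Monotonicity and \eqref{subadd} give $f(n)\le\phi(n)\le f(2n)$.

\subsection{Plan of the construction}
As in \cite{HM,Me}, the growth comes from \emph{blue} sites, each carrying a free bit, and Turing machines limit the number of these sites. We do not ask one configuration to be rich at every scale. The rules forbid an excess of blue sites, and each scale $n$ is served by its own configuration, whose blue sites form a grid set. A grid set is described by $d$ one-dimensional sequences. So we first show how to test such sequences while creating few patterns.

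\subsection{Sparse computations}
Apart from the bound on $N_n(Z)$, the next proposition is the theorem of Aubrun--Sablik \cite{AS} and Durand--Romashchenko--Shen \cite{DRS}. Boards come from \cite{Ro}. The ideas of making them sparse and of using coprime bases come from \cite{Me}.

\begin{prop}\label{simulate}
Let $Y$ be an effectively closed $\ZZ$-subshift. There are a $\ZZ^2$ SFT $Z$, a one-block map from $Z$ onto $\{(y_s)_{(s,t)\in\ZZ^2}:y\in Y\}$, and $C\in\NN$, such that $N_n(Z)\le n^CN_{n^C}(Y)$ for all $n\ge2$.
\end{prop}

\begin{proof}
We display the letter $y_{t-s}$ at $(s,t)$. A final shear gives the stated form, and at worst replaces $N_n$ by $N_{2n}$. Begin with a layer of this kind, with $y$ unrestricted.

\smallskip\noindent\emph{Boards.}
Superimpose $X_{5,3}$, $X_{125,3}$ and $X_{5,81}$. Require the first two to share their $3$-ruler, and the first and third to share their $5$-ruler. A line is \emph{active} if its digit in $X_{5,3}$ is $1$. A \emph{processor} is a node of $X_{5,3}$ on two active lines. The processors of level $k$ form a coset of $5^k\ZZ\times3^k\ZZ$.

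Cut each active row just after every node of $X_{125,3}$ whose column has digit $1$ in the $125$-ruler. Cut each active column just after every node of $X_{5,81}$ whose row has digit $1$ in the $81$-ruler. The cuts divide the processors of level $k$ into \emph{boards}, each $25^k$ processors wide and $27^k$ high. Processor $(i,j)$ of a board lies on the letter
\[
y_{t_0+3^kj-5^ki},
\]
where $t_0$ depends on the board. The lower left corners of the boards form a coset of $125^k\ZZ\times81^k\ZZ$. Since $125$ and $81$ are coprime, $t_0$ takes every integer value for each $k$.

\smallskip\noindent\emph{The machine.}
Each board runs a deterministic multitape Turing machine, one step per row. The tapes are initially blank and are as long as the board is wide. There is also a read-only \emph{probe}, which at time $j$ and position $i$ sees the letter at processor $(i,j)$. The machine does the following.
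\begin{enumerate}
\item It measures the tape length $25^k$ and computes $k$.
\item It finds $0\le a\le b<5^k$ with $3^kb-5^ka=1$. It writes down a route of $k$ stages, each consisting of $a$ moves to the right and $b-a$ pauses.
\item It moves the probe along the route, one instruction per step, and copies the letter seen at the start of each stage.
\item It runs $k$ steps of an enumeration of the forbidden words of $Y$. It signals an error if one of them is a prefix of the copied word.
\end{enumerate}
It idles if it finishes or runs out of tape. Apart from the initial scan, it needs space $5^kk^{O(1)}$, and its total time is $25^kk^{O(1)}$. So it finishes on the boards of every large level. The copied word is $y_{t_0+\tau}\cdots y_{t_0+\tau+k-1}$, where $\tau$ depends only on $k$. As $t_0$ takes every value, no board signals an error if and only if $y\in Y$.

\smallskip\noindent\emph{Local rules.}
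Use the usual encoding of space-time diagrams by Wang tiles, with the state and the scanned symbols shared along each row, and with an input letter on each tile. Use four border colours, each of which can occur on only one of the four sides of a tile. A rectangle with given input letters then has exactly one tiling with the border colours on its boundary if the run has no error, and none otherwise.

Give every site four edge colours. At a processor they form a tile with the correct letter. Elsewhere opposite edges have equal colours, and the colours along inactive lines are blank. Adjacent sites agree on their common edge, except across a cut, where they show the appropriate border colours. This defines $Z$. In each point of $Z$ we have $y\in Y$. Every $y\in Y$ occurs, as we see by choosing rulers with no infinite level.

\smallskip\noindent\emph{Counting.}
Consider an $n$-square, and let $k$ be least with $3^k\ge n$. There are polynomially many choices for the three hierarchical layers in the square, and for the positions of the four rulers modulo the $k$-th powers of their bases. Given these, the colours on lines of level at most $k$ are determined by the letters within distance $125^k$ of the square. These letters come from a word of $Y$ of length $n^{O(1)}$. At most one row and one column of higher level meet the square. Each has at most one processor and one cut there, so together they contribute a bounded factor.
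\end{proof}

\subsection{End of the construction}

\begin{prop}\label{build}
Let $f:\NN\to[1,\infty)$ and $\kappa:\NN\to\NN$ be upper semicomputable, with $\kappa$ non-decreasing. There are a $\ZZ^d$ SFT $X$ and $C\in\NN$ such that:
\begin{itemize}
\item[(i)] $\log N_n(X)\le f(n)+C\kappa(n^C)\log n$ for all $n\ge2$;
\item[(ii)] $\log N_n(X)\ge|S|$ whenever $S$ is an $(r,K)$-grid set in an $n$-cube, $F_S\le f$, and $K\le\kappa(3^r)$.
\end{itemize}
\end{prop}

\begin{proof}
Consider a $3$-ruler and a set $A\subset\ZZ$. Each finite interval $J$ and each $k\in\NN$ give a \emph{profile} $(|J|;n_1,\dots,n_k)$ of $A$, where $n_j$ counts the elements of $A\cap J$ of level $j$. Enumerate computably all tuples $(i;m;n_1,\dots,n_k)$ with $1\le i\le d$, $m,k\in\NN$ and $n_j\ge0$. A sequence $\theta\in\{0,1\}^\NN$ \emph{permits} the tuples at whose indices it equals $1$. Call $\theta$ \emph{sound} if
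\[
\sum_{j=1}^k\prod_{i=1}^dn^i_j\le f(m)
\]
whenever it permits $(i;m;n^i_1,\dots,n^i_k)$ for each $i=1,\dots,d$.

Let $Y_i$ be the set of triples, consisting of a $3$-ruler, a binary sequence $\beta_i$ and a set $A_i\subset\ZZ$, such that:
\begin{itemize}
\item $\beta_i$ has a constant value $\theta_k$ on each finite level $k$, and $\theta$ is sound;
\item $\theta$ permits $(i;\pi)$ for every profile $\pi$ of $A_i$;
\item for every finite interval $J$, the set $A_i\cap J$ is a union of at most $\kappa(|J|)$ arithmetic progressions.
\end{itemize}
Any violation is visible in a finite word. These words can be enumerated, because $f$ and $\kappa$ are upper semicomputable. So $Y_i$ is an effectively closed subshift; it has points with $A_i=\emptyset$. On an interval of length $n\ge2$ there are $n^{O(1)}$ choices for the ruler and $\beta_i$, and at most $(n^3+1)^{\kappa(n)}$ for $A_i$. Hence $\log N_n(Y_i)=O(\kappa(n)\log n)$.

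Take $Z_i$ from Proposition \ref{simulate}. We pull a $\ZZ^2$ SFT back to $\ZZ^d$ by making it constant in the other $d-2$ directions, which does not change $N_n$. Superimpose the pullbacks of the $Z_i$ under $v\mapsto(v_i,v_{i+1})$, with indices modulo $d$. The point of $Y_i$ is then read along the $i$-th axis. For each $i\ge2$, add the pullback of $X_{3,3}$ under $v\mapsto(v_1,v_i)$. Require its rulers to be those of $Y_1$ and $Y_i$, and require $\beta_1(v_1)=\beta_i(v_i)$ at its nodes. This forces a common $\theta$ in all directions.

Call $v$ \emph{blue} if $v_i\in A_i$ for all $i$ and $(v_1,v_i)$ is a node for all $i\ge2$. Give each blue site a free bit. This defines $X$.

All coordinates of a blue site have the same level. By soundness, an $n$-cube contains at most $f(n)$ blue sites of finite level. There is at most one blue site of infinite level. With Propositions \ref{skeleton} and \ref{simulate}, this gives (i).

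For (ii), take $\xi=0$ and $A_i=\bigcup_cA_i^c$ in each direction, with $\beta_i(0)=0$. Let $\theta$ permit exactly the tuples $(i;\pi)$ with $\pi$ a profile of $A_i$. The blue set is then $S$. Each sum in the definition of soundness counts points of $S$ in an $m$-cube, so $\theta$ is sound. An interval of length at most $3^r$ contains at most one element of $A_i$, and a longer interval $J$ has $\kappa(|J|)\ge K$. So all rules hold, and the bits on $S$ give $2^{|S|}$ patterns.
\end{proof}

\begin{proof}[Proof of (c)$\Rightarrow$(a) in Theorem \ref{main}]
We have $f(n)/\log n\to\infty$, and we may replace $f$ by $\max(f,1)$. The number $h=\lim f(n)/n^d=\inf f(n)/n^d$ is upper semicomputable. If $h>0$, then \cite{HM} gives an SFT of entropy $h$, and it has $\log N_n\sim f(n)$.

Suppose $h=0$. Apply Proposition \ref{build} with
\[
\kappa(n)=\max\Bigl(1,\Bigl\lfloor\inf_{m\ge\log n}\sqrt{f(m)/\log(2m)}\Bigr\rfloor\Bigr).
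\]
This function is upper semicomputable, non-decreasing and unbounded. For large $n$ we may take $m=n$ in the infimum defining $\kappa(n^C)$. So (i) gives
\[
\log N_n(X)\le f(n)+O\bigl(\sqrt{f(n)\log n}\bigr)=(1+o(1))f(n).
\]
Given $\eps>0$, take $K$ from Lemma \ref{grids}, and then a large $r$ with $\kappa(3^r)\ge K$. By (ii) there is $L$ such that $\log N_{n+L}(X)\ge(1-\eps)f(n)$ for all $n\ge3^r$. Hence $\log N_n(X)\approx f$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{main}(2)]
Again assume $f\ge1$. Apply Proposition \ref{build} with $\kappa\equiv d$, so that $\log N_n(X)\le f(n)+O(\log n)$.

Given $n$, put $M=\lfloor f(n)\rfloor$ and $t=\lceil M^{1/d}\rceil$. The lexicographically first $M$ points of $[0,t)^d$ form a disjoint union of boxes $B_1,\dots,B_d$, some possibly empty. Let $s$ be the least multiple of $3^d$ with $s\ge4nM^{-1/d}$. Then
\[
S=\bigcup_{c=1}^d\bigl(sB_c+3^{c-1}(1,\dots,1)\bigr)
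\]
is a $(0,d)$-grid set with $M$ points. It lies in a cube of side $st$, and $st=O(n)$ because $M\le f(1)n^d$.

If an $m$-cube contains two points of $S$, then $m\ge2s/3$, and the cube contains at most
\[
(m/s+2)^d\le(4m/s)^d\le M(m/n)^d
\]
points of $S$. For $m\le n$ this is at most $f(m)$ by regularity. For $m\ge n$ we have $|S|\le f(m)$. So $F_S\le f$, and (ii) gives $\log N_{C'n}(X)\ge f(n)-1$ for a constant $C'$.
\end{proof}

\section{Further remarks on growth types}\label{remarks}

\subsection{Entropy dimensions}
Let $\underline D(X)$ and $\overline D(X)$ be the lower and upper limits of $\log\log N_n(X)/\log n$. In the hierarchy of Zheng and Weihrauch \cite{ZW}, $\Pi_1$ is the class of upper semicomputable reals. The classes $\Sigma_2$ and $\Pi_3$ consist of the suprema and of the upper limits, respectively, of upper semicomputable sequences; see also \cite[\S4]{Me}.

\begin{cor}
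The pairs $(\underline D(X),\overline D(X))$ of $\ZZ^d$ SFTs with more than one point are exactly the pairs $(\alpha,\beta)\in\Sigma_2\times\Pi_3$ with $0\le\alpha\le\beta\le d$.
\end{cor}

\begin{proof}
Necessity follows from the upper semicomputability of $N_n$, as in \cite{Me}. Conversely, write $\alpha=\sup a_k$ and $\beta=\limsup b_k$, with upper semicomputable sequences satisfying $a_k\ge0$ and $0\le b_k\le d-1/k$. Put $n_k=2^{(k!)^3}$. Let $f$ be the supremum of the regular functions
\[
(1+\ln n)^2,\qquad\psi_k(n)=n^{a_k}/k,\qquad\phi_k(n)=n_k^{b_k}\min(1,n/n_k)^d\qquad(k\in\NN).
\]
Since $\psi_k(n)\le n^d/k$ and $\phi_k(n)\le n^dn_k^{-1/k}$, only a computably bounded set of $k$ matters for each $n$. So $f$ is regular and upper semicomputable, and some SFT has $\log N_n\sim f(n)$.

The $\psi_k$ give $\underline D\ge\alpha$, and all are at most $n^\alpha$. At $n=n_k^k$ with $k\ge d$, we have $\phi_j(n)\le n^{d/k}$ for $j\le k$ and $\phi_j(n)\le1$ for $j>k$. Hence $\underline D=\alpha$. Each $\phi_k$ is bounded, and $\phi_k(n)\le n^{b_k}$ with equality at $n_k$. Hence $\overline D=\beta$.
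\end{proof}

Taking $\alpha=\beta$ shows that the exact entropy dimensions form the class $[0,d]\cap\Sigma_2$. Part (3) of \cite[Theorem 5.1]{Me}, which is also quoted in \cite{GS,ST}, gives the strictly smaller class $[0,d]\cap\Delta_2$. The necessity argument there assumes that the limit of a convergent upper semicomputable sequence lies in $\Delta_2$. In fact every $\Sigma_2$ number is such a limit, namely $\lim_k\max_{j\le k}a_j$. The same phenomenon occurs for densities of recursively enumerable sets \cite{DJS}.

\subsection{Power laws}

\begin{cor}
For $0<\alpha\le d$, there is a $\ZZ^d$ SFT with $\log N_n\sim n^\alpha$ if and only if $\alpha\in\Pi_1$. For computable $\alpha\in(0,d)$ and for $c>0$, there is one with $\log N_n\sim cn^\alpha$ if and only if $c\in\Sigma_2$.
\end{cor}

\begin{proof}
For necessity, $\alpha=\inf_{n\ge n_0}\log(2\log N_n)/\log n$ for large $n_0$ in the first case, and $c=\sup_k\inf_{n\ge k}n^{-\alpha}\log N_n$ in the second. For sufficiency, apply Theorem \ref{main} to $n^\alpha$ in the first case. In the second, write $c=\sup c_k$ with $(c_k)$ non-negative and upper semicomputable, and use $\max(1,\sup_k\min(c_kn^\alpha,n^d/k))$.
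\end{proof}

\subsection{Polynomial growth}
One would like to drop the growth hypothesis from Theorem \ref{main}(1). This is impossible, because a further restriction appears at polynomial growth.

\begin{prop}
For every $A\in\NN$ there is a computable Shearer function $f\ge A\log n$ that does not represent the growth type of any $\ZZ^d$-subshift.
\end{prop}

\begin{proof}
We first show that every subshift satisfies
\begin{equation}\label{extra}
N_{m+u}\le N_m^{2^d-1}\Bigl(m+\frac{N_m}{\lfloor m/u\rfloor}\Bigr)\qquad(1\le u\le m).
\end{equation}
The $2^d-1$ corner $m$-cubes of $[0,m+u)^d$ other than $[0,m)^d$ cover everything except $[0,u)^d$. So $N_{m+u}\le N_m^{2^d-1}T$, where $T$ is the largest number of patterns on $[0,m)^d$ that agree outside $[0,u)^d$.

Take $T$ such patterns, and extend each to a point of the subshift. Discard those whose block on $[0,u)^d$ occurs in the common part at a position $jue_1$ with $1\le j<\lfloor m/u\rfloor$. At most $m$ are discarded. Read each remaining point on the cubes $[0,m)^d-jue_1$, for $0\le j<\lfloor m/u\rfloor$. The resulting patterns are all distinct. Indeed, a coincidence with $j=j'$ forces equal corner blocks, and one with $j<j'$ places a corner block at $(j'-j)ue_1$ in the common part. So $(T-m)\lfloor m/u\rfloor\le N_m$, which proves \eqref{extra}.

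Now put $t_j=2^{dj}$, $w_j=2^{t_j}$ and $b_j=4At_j$. Let $\mu_j$ spread mass $b_j$ uniformly on each of the $2^d$ corner $w_j$-cubes of a $w_j^2$-cube. Let $f$ be the supremum of $A\log(2n)$ and all the $F_{\mu_j}$. For $i>j$ and $n\le w_j^2$, we have $F_{\mu_i}(n)\le b_i/w_i\le A$. So $f$ is a computable Shearer function. Since $|\mu_i|\le b_j$ for $i<j$, it satisfies
\[
f(w_j^2-2w_j)\le b_j,\qquad f(w_j^2)\ge2^db_j .
\]

Suppose $\log N_n\approx f$, and let $L$ correspond to $\eps$. Put $m=w_j^2-2w_j-L$ and $u=2w_j+2L$. For large $j$ we have $\log N_m\le(1+\eps)b_j$. As $2^{b_j}\ge w_j^4$, inequality \eqref{extra} gives
\[
\frac{2^db_j}{1+\eps}\le\log N_{m+u}\le2^d(1+\eps)b_j-\frac{b_j}{4A}+O(1).
\]
This is false for small $\eps$ and large $j$.
\end{proof}

When $\log N_n/\log n$ does not tend to infinity, Theorem \ref{main} gives only the coarser classification in part (2), and we do not determine the growth types. We also leave open whether $\approx$ can be replaced by $\sim$ in part (1) when $g(n+1)\not\sim g(n)$, the case in which $\sim$ is not preserved by conjugacy.

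\end{document}
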